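\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
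\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\title{Log pairs of smallest volume in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\Phi_l$ be the hyperstandard set of numbers $1-k/(lm)$ with $0\le k\le l$ and $m\ge1$, and let $u_1=l$, $u_{i+1}=u_i(u_i+1)$. For every $n$ and every $l\ge(2n+4)^{(n+2)^3}$ we prove that the smallest volume of an $n$-dimensional log canonical pair $(X,B)$ with coefficients in $\Phi_l$ and ample $K_X+B$ is exactly $1/u_{n+2}^n$. It is attained by one pair only, which is $\bP^n$ with $n+2$ hyperplanes. For $l=2$ this formula is a conjecture of Koll\'ar, which we do not settle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

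Let $(X,B)$ be a complex projective log canonical pair of dimension $n$ with ample $K_X+B$. Its \emph{volume} is the number $(K_X+B)^n$. For a set $\cS\subset[0,1]$, denote by $K^n(\cS)$ the infimum of the volumes of such pairs with coefficients in $\cS$.

\begin{question}
  What is the number $K^n(\cS)$, and which pairs attain it?
\end{question}

That there is something to compute is guaranteed by the following theorem.

\begin{theorem}[Alexeev \cite{Ale94} for $n=2$, Hacon--McKernan--Xu \cite{HMX14}]
  If $\cS$ satisfies the descending chain condition then so does the set of volumes. In particular, $K^n(\cS)$ is positive and is attained.
\end{theorem}

We consider the \emph{hyperstandard} sets of \cite{PS09},
\[
  \Phi_l=\Big\{1-\frac{k}{lm}\ :\ k,m\in\bZ,\ 0\le k\le l,\ m\ge1\Big\},\qquad l\ge2.
\]
They are closed under adjunction, and every finite set of rational coefficients lies in one of them. The set $\Phi_2$ consists of the standard coefficients $1-\frac1m$ and $1$, and it is contained in every $\Phi_l$.

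\begin{example}\label{ex:main}
  Put $u_1=l$ and $u_{i+1}=u_i(u_i+1)$. Take $n+2$ hyperplanes $L_i\subset\bP^n$ in general position and
  \[
    B=\frac1l L_0+\sum_{i=1}^{n+1}\Big(1-\frac1{u_i+1}\Big)L_i .
  \]
  Then $K_{\bP^n}+B$ has degree $1/u_{n+2}$ and volume $1/u_{n+2}^n$.
\end{example}

For $l=2$ the coefficients are $\frac12,\frac23,\frac67,\frac{42}{43},\dots$. This is the example of Koll\'ar \cite{Kol94}, which is conjectured to attain $K^n(\Phi_2)$, see \cite{HMX13,Tot24}. Here is some of what the literature offers.
\begin{enumerate}
\item For surfaces, Alexeev and Mori \cite{AM04} gave an effective lower bound. For the empty boundary it is about $10^{-3\cdot10^{10}}$, see \cite[\S10]{AL19}.
\item Starting from four lines in the plane, Alexeev and Liu \cite{AL19} constructed a surface of volume $1/48983$ and a pair with nonempty reduced boundary of volume $1/462$. Totaro \cite{Tot24} extended the first example to all dimensions.
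\item For surfaces with reduced boundary, the minimum is $1/462$ if the boundary is nonempty \cite{LS23}, and $1/825$ if the non-klt locus is nonempty \cite{LL23}. For stable surfaces of Picard rank one it is $1/6351$ \cite{LL26}.
\item For smooth projective threefolds of general type the minimum is $1/420$ \cite{BDY26}.
\end{enumerate}

Alexeev and Liu also ask why it should be enough to look at four lines, and offer heuristic reasons \cite[\S9]{AL19}. Our main result says that, once $l$ is large, the $n+2$ hyperplanes beat all other pairs, whatever their singularities and Picard rank.

\begin{theorem}\label{thm:main}
  Let $n\ge1$, $l\ge(2n+4)^{(n+2)^3}$ and $u=u_{n+2}$. Let $(X,B)$ be a projective log canonical pair of dimension $n$ with coefficients in $\Phi_l$ and ample $K_X+B$. Then:
  \begin{enumerate}
  \item $(K_X+B)^n\ge1/u^n$, with equality only for the pair of Example~\ref{ex:main}. Thus $K^n(\Phi_l)=1/u_{n+2}^n$.
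  \item There are a resolution $\pi\colon Y\to X$ and a big base point free divisor $M$ on $Y$ such that $u\,\pi^*(K_X+B)-M$ is $\bQ$-linearly equivalent to an effective divisor.
  \end{enumerate}
\end{theorem}

The same minimum holds for any set between $\Phi_2\cup\{1/l\}$ and $\Phi_l$. We know of no earlier exact value of $K^n(\cS)$ with $n\ge3$. Part (2) has the following consequences.

\begin{corollary}\label{cor:main}
  Under the same assumptions, the Seshadri constant of $K_X+B$ at a very general point is at least $1/u$, and $|\lfloor m(K_X+B)\rfloor|$ defines a birational map for every multiple $m$ of $l$ with $m>(n+1)u$.
\end{corollary}

The first bound is sharp, and in the second one $n+1$ cannot be replaced by $n+1-\frac1l$.

The theorem does not give the exact minimum for small $l$. In particular, it proves neither Koll\'ar's conjecture for $\Phi_2$ nor the optimality of $1/48983$. For standard coefficients, and so for smooth open varieties of general type, it gives only the explicit lower bound $(l+1)^{-n2^{n+1}}$ with $l=(2n+4)^{(n+2)^3}$.

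\medskip

Section~\ref{sec:method} passes to the cone over $X$ and states the three steps of the proof. Section~\ref{sec:polytopes} solves a problem about lattice polytopes. It adapts the product-sum inequalities of Averkov \cite{Ave12,AKN15} (see \cite{Zou24} for a version with a parameter) and an argument of Soundararajan \cite{Sou05}. Section~\ref{sec:example} checks Example~\ref{ex:main}. In Section~\ref{sec:toric} we show that a pair without pencils of small degree is governed by a Laurent polynomial, so that Section~\ref{sec:polytopes} applies to it. The pencils come from the logarithmic Gauss map, cf.~\cite{Kap91}.

The induction on dimension enters in Section~\ref{sec:subvarieties}, through adjunction to covering families, as in \cite[\S4]{HMX14}. Section~\ref{sec:lower-bound} combines it with the successive minima of Ambro and Ito \cite{AI20} and finishes the proof.

We work over $\bC$. We call a divisor \emph{$\bQ$-effective} if it is $\bQ$-linearly equivalent to an effective one.

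\section{The method of proof}\label{sec:method}

Fix $l\ge2$ and a projective log canonical pair $(X,B)$ of dimension $n\ge1$ with coefficients in $\Phi_l$ and ample $K_X+B$. Choose a rational $n$-form $\omega$, let $K_X=\dv\omega$, and put
\[
  A=l(K_X+B),\quad e=A^n,\quad d=u_{n+2}/l,\quad N=n+1,\quad \tau=2n+4 .
\]
We want to prove that $e\ge d^{-n}$. The ring
\[
  S=\bigoplus_{j\ge0}S_j,\qquad S_j=H^0(X,\lfloor jA\rfloor)\,t^j,
\]
is a finitely generated normal domain of dimension $N$, with fraction field $\bK=\bC(X)(t)$.

For a rational $r$-canonical form $\eta$ and a divisorial valuation $\nu$ with value group $\bZ$, we call $\nu(\eta)+r$ the \emph{log order} of $\eta$ at $\nu$. In a finite field extension it is multiplied by the ramification index. If $\eta$ has only logarithmic poles on some projective normal crossing model, then all its log orders are nonnegative.

The field $\bK$ carries the $l$-canonical form
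\[
  \Omega=t^{-1}(\omega\wedge\dlog t)^{l},
\]
which is homogeneous of degree $-1$. We write $\alpha(\nu)\in\bZ$ for its log order at $\nu$.

Let $p\colon V\to X$ be the projective cone $\Proj S[t_0]$, $\deg t_0=1$, with its vertex replaced by a copy $H_0$ of $X$. Let $H$ be the divisor at infinity. The divisors $H$ and $H_0$ are disjoint and $\bQ$-Cartier, $H$ is semiample and big, and
\[
  H^N=e,\qquad H-H_0=p^*A-\dv t .
\]
We denote their pullbacks by the same letters, and put $\beta(\nu)=\nu(H-H_0)$.

\begin{lemma}\label{lem:alpha}${}$
  \begin{enumerate}
  \item Let $E\subset X$ be a prime divisor, $b$ its coefficient in $B$, and $c$ the denominator of its coefficient in $A$. The prime divisor $\nu$ of $\Spec S$ over $E$ has
    \begin{equation}\label{eq:alpha}
      \alpha(\nu)=lc(1-b)\in\{0,1,\dots,l\}.
    \end{equation}
    The prime divisors of $\Spec S$ which dominate $X$ have $\alpha=l$.
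  \item For every divisorial valuation $\nu$ of $\bK$ and every $0\ne s\in S_j$ one has
    \[
      \nu(s)\ge-j\beta(\nu)\ge-j\alpha(\nu).
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) The valuation $\nu$ is the monomial extension of $c\ord_E$ with $\nu(t)=c\ord_EA$. So $\alpha(\nu)=lc(\ord_EK_X+1)-\nu(t)=lc(1-b)$. If $b=1-k/(lm)$ then $c$ divides $m$, and $\alpha(\nu)=ck/m\le l$. The last statement is clear.

  (2) The first inequality follows from the definition of $S_j$. If $j$ is sufficiently divisible then it is an equality for some $s$, because $|jA|$ is free. Since $(X,B)$ is log canonical, $s\Omega^j$ has logarithmic poles on the product of a log resolution of $(X,B)$ with $\bP^1$. Hence $\nu(s)+j\alpha(\nu)\ge0$, and $\alpha\ge\beta$.
\end{proof}

On any normal model of $\bK$ put $\Gamma=-\frac1l\dv\Omega$. This divisor has coefficients $1-\alpha/l$, and $K+\Gamma\sim_\bQ0$. One has $\alpha=\beta=1$ along $H$ and $\alpha=\beta=-1$ along $H_0$. Therefore the divisor
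\[
  \Delta=\Gamma+(H-H_0)/l
\]
on $V$ is effective, contains $H$ and $H_0$ with coefficient $1$, and $K_V+\Delta\sim_\bQ(H-H_0)/l$. Also, on any resolution $W\to V$ and for any rational $s>0$,
\begin{equation}\label{eq:sections}
  H^0\big(W,\lceil sH-\Gamma\rceil\big)\subset\bigoplus_{j<s+1/l}S_j .
\end{equation}
Indeed, by Lemma~\ref{lem:alpha}(1) these functions have no poles on $\Spec S$, and their pole order along $H$ is at most $\lceil s-1+1/l\rceil$.

\begin{definition}
  Let $w$ be a positive integer. A \emph{frame of degree at most $w$} is a collection $x=(x_0,\dots,x_n)$ of algebraically independent homogeneous elements of $S$ with degrees $w_i\le w$.
\end{definition}

The proof consists of the following three statements.

\begin{proposition}\label{prop:pencils}
  If there is a frame of degree at most $w$, then on some resolution $\pi\colon Y\to X$ there is a big base point free divisor $M$ such that $n\tau lw\,\pi^*A-M$ is $\bQ$-effective.
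\end{proposition}

\begin{proposition}\label{prop:toric}
  Assume that $l\ge2n$ and that there is a frame of degree at most $w$ with $e\,(lw)^n\le l/\tau^{2n}$. Then both conclusions of Theorem~\ref{thm:main} hold for $(X,B)$.
\end{proposition}

\begin{proposition}\label{prop:frame}
  Assume that $K^m(\Phi_l)=1/u_{m+2}^m$ for $1\le m<n$. Then for some $w$ there is a frame of degree at most $w$ with
  \[
    lw\le\tau^{N^3}d/l\qquad\text{or}\qquad e\,(lw)^{N}\le\tau^{N^3}d .
  \]
\end{proposition}

The constants here are crude, but they do not depend on $l$. If Proposition~\ref{prop:toric} does not apply, then the other two propositions give a bound which is better than the required one by a factor proportional to $l$. For large $l$ this factor outweighs the constants.

We will use the following standard fact twice.

\begin{lemma}\label{lem:regularity}
  Let $\varphi\colon Y\to\bP^k$ be a surjective morphism from a smooth projective variety of dimension $k$. Let $Q$ be a big and nef $\bQ$-divisor on $Y$ whose fractional part has simple normal crossing support. Then $\varphi_*\cO_Y(K_Y+\lceil Q\rceil)\otimes\cO(k)$ is globally generated.
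\end{lemma}

\begin{proof}
  By the relative and the absolute Kawamata--Viehweg vanishing, this sheaf is $0$-regular in the sense of Mumford.
\end{proof}

\section{Combinatorial problem}\label{sec:polytopes}

By induction on $r$ one has
\begin{equation}\label{eq:sylvester}
  \frac1l-\sum_{i=1}^r\frac1{u_i+1}=\frac1{u_{r+1}}=\frac1l\prod_{i=1}^r\frac1{u_i+1}.
\end{equation}

\begin{lemma}\label{lem:sylvester}
  Let $b_1\ge\dots\ge b_r>0$ be real numbers such that $1-l\sum_{i\le j}b_i\ge\prod_{i\le j}b_i$ for all $j\le r$. Then $\sum b_i\le\sum_{i\le r}1/(u_i+1)$, with equality only if $b_i=1/(u_i+1)$ for all $i$.
\end{lemma}

\begin{proof}
  We follow \cite{Sou05} and use induction on $r$. Put $a_i=1/(u_i+1)$ and suppose that $\sum b_i\ge\sum a_i$. By \eqref{eq:sylvester}, $\prod b_i\le\prod a_i$. Let $j$ be the largest index with $b_j\cdots b_r\le a_j\cdots a_r$. Then $b_j\cdots b_h\le a_j\cdots a_h$ for $j\le h\le r$. Since the $b_i$ are nonincreasing, Abel summation gives
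  \[
    \sum_{i\ge j}(a_i-b_i)\ge\sum_{i\ge j}b_i\log(a_i/b_i)\ge0 .
  \]
  The first inequality is strict unless $a_i=b_i$ for all $i\ge j$. We conclude by applying the induction hypothesis to $b_1,\dots,b_{j-1}$.
\end{proof}

\begin{theorem}\label{thm:polytopes}
  Let $\Lambda$ be a lattice of rank $N$ with a surjection $\deg\colon\Lambda\to\bZ$. In the hyperplane $\deg=1$ of $\Lambda_\bR$, let $\Pi$ be a lattice polytope and $P\subset\Pi$ a polytope of dimension $n$. Assume that the facets of $P$ are given by inequalities $\xi_i\ge0$, where $\xi_i\in\Lambda^\vee$ and $k_i:=-\min_\Pi\xi_i\le l$.

  Let $\theta$ be the largest number such that $P$ contains a translate $z+\theta\Pi$. Then $\theta$ is rational, $z$ can be chosen rational, and $\theta\ge1/d$. If $\theta=1/d$ then, after renumbering, $k_1=\dots=k_N=l$ and $\sum_{i=1}^N(\xi_i+l)/(u_i+1)=1$ on $\Pi$.
\end{theorem}

\begin{proof}
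  The $k_i$ are integers, and $k_i\ge0$ because $P\subset\Pi$. Let $\mu\ge0$ be the minimum of $\deg z'$ subject to $\xi_i(z')\ge k_i$ for all $i$. Writing $z=\theta z'$ we see that $\theta=1/(1+\mu)$. By linear programming duality there are $\lambda_i\ge0$, at most $N$ of them nonzero, with $\sum\lambda_i\xi_i=\deg$ and $\sum\lambda_ik_i=\mu$. Put $q_i=\theta\lambda_i$ and $\delta_i=\xi_i+k_i$. The $\delta_i$ take nonnegative integer values at the vertices of $\Pi$, and
  \[
    \sum q_i\delta_i=1\ \text{ on }\Pi,\qquad \sum q_ik_i=1-\theta .
  \]
  Number the nonzero ones among the numbers $b_i=q_ik_i/l$ so that $b_1\ge\dots\ge b_r$. Here $r\le N$. We claim that for $j\le r$
  \begin{equation}\label{eq:product-sum}
    1-\sum_{i\le j}q_ik_i\ \ge\ \prod_{i\le j}q_i\ \ge\ \prod_{i\le j}b_i .
  \end{equation}

  The second inequality holds since $k_i\le l$. For the first one, put $m=\sum_{i\le j}k_im_i$ and consider the linear forms $m_i-q_im$ in the variables $m_1,\dots,m_j$. Their determinant is the left side of \eqref{eq:product-sum}, which is positive. If it were smaller than $\prod_{i\le j}q_i$, then Minkowski's theorem would give a nonzero integer vector with $|m_i-q_im|<q_i$ for all $i\le j$. Since $q_i<1$, one has $m\ne0$, and we can take $m\ge1$. Then $0<m_i<(m+1)q_i$.

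  At a vertex of $\Pi$, the integer $\sum_{i\le j}m_i\delta_i$ is now less than $m+1$. So this function is at most $m$ on all of $\Pi$. But at an interior point of $P$ one has $\delta_i>k_i$, so it is greater than $m$ there. This contradiction proves \eqref{eq:product-sum}.

  By Lemma~\ref{lem:sylvester} and \eqref{eq:sylvester}, $\theta=1-l\sum b_i\ge l/u_{r+1}\ge1/d$. If $\theta=1/d$ then $r=N$ and $b_i=1/(u_i+1)$. In that case \eqref{eq:product-sum} for $j=N$ consists of equalities, so $q_i=b_i$ and $k_i=l$.
\end{proof}

\section{Example with volume $1/u_{n+2}^n$}\label{sec:example}

The pair of Example~\ref{ex:main} is klt and has coefficients in $\Phi_l$. By \eqref{eq:sylvester}, the degree of $K_{\bP^n}+B$ is $1/u$, where $u=u_{n+2}$. So its volume is $1/u^n$ and its Seshadri constant is $1/u$.

Now take $m=(n+1)u-u/l+1$. Since $u/l=\prod_{i\le n+1}(u_i+1)\equiv1\pmod l$, the number $m$ is divisible by $l$ and is congruent to $1$ modulo each $u_i+1$. Hence
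\[
  \deg\lfloor m(K_{\bP^n}+B)\rfloor=\frac ml-\sum_{i=1}^{n+1}\Big(\frac{m-1}{u_i+1}+1\Big)=\frac1l+\frac{m-1}u-(n+1)=0 ,
\]
and the corresponding map is constant. This justifies the remark after Corollary~\ref{cor:main}.

\section{Why only $n+2$ hyperplanes?}\label{sec:toric}

In this section we prove Propositions~\ref{prop:pencils} and \ref{prop:toric}. We say that $\phi\in\bC(X)$ has \emph{height at most $h$} if $\phi^r=s/s'$ for some $r\ge1$ and $s,s'\in S_j$ with $j\le rh$.

\begin{lemma}\label{lem:heights}
  Let $\phi_1,\dots,\phi_n$ be algebraically independent, of heights at most $h_1,\dots,h_n$. Then $e\,h_1\cdots h_n\ge1$, and on some resolution $\pi\colon Y\to X$ there is a big base point free divisor $M$ such that $(\sum h_i)\pi^*A-M$ is $\bQ$-effective.
\end{lemma}

\begin{proof}
  Choose $Y$ so that the $\phi_i$ are morphisms to $\bP^1$, and let $F_i$ be their polar divisors. Then $h_i\pi^*A-F_i$ is $\bQ$-effective. Since $\pi^*A$ and the $F_i$ are nef, $e\,h_1\cdots h_n\ge F_1\cdots F_n\ge1$. Take $M=\sum F_i$.
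\end{proof}

For homogeneous $x_0,\dots,x_n\in S$ of degrees $w_i$, define their \emph{Jacobian} by
\[
  J(x)=(dx_0\wedge\dots\wedge dx_n)^l/\Omega .
\]
By Lemma~\ref{lem:alpha}(1), $\Omega$ vanishes along no divisor of $\Spec S$. So $J(x)$ is an element of $S$, of degree $l\sum w_i+1$. For a frame $x$ we also put $g=J(x)/(x_0\cdots x_n)^l$. This function has degree $1$, and
\begin{equation}\label{eq:g}
  \Omega=(\dlog x_0\wedge\dots\wedge\dlog x_n)^l/g .
\end{equation}

\begin{lemma}\label{lem:gauss}
  Let $x$ be a frame of degree at most $w$, let $0\ne y\in S_j$, and write $\dlog y=\sum\phi_i\dlog x_i$.
  \begin{enumerate}
  \item The $\phi_i$ lie in $\bC(X)$ and have height at most $j+Nw+1$.
  \item If $y=J(x)$, then $n$ of the $\phi_i$ are algebraically independent, and their height is at most $\tau lw$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) By Cramer's rule, $\phi_i^l=x_i^l\,J(x_0,\dots,y,\dots,x_n)/\big(y^lJ(x)\big)$, with $y$ in the $i$-th place.

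  (2) By (1), the height is at most $(l+1)Nw+2\le\tau lw$. Let $\bK_0$ be the algebraic closure of $\bC(\phi_0,\dots,\phi_n)$ in $\bK$, and choose a transcendence basis $\psi_1,\dots,\psi_r$ of $\bK_0$ among the $\phi_i$. Write $d\phi_i=\sum_kc_{ik}\,d\psi_k$. The matrix $(c_{ik})$ has entries in $\bK_0$ and rank $r$. Since $\dlog y$ is closed,
  \[
    \sum_kd\psi_k\wedge\sum_ic_{ik}\dlog x_i=0 .
  \]
  By Cartan's lemma, $\sum_ic_{ik}\dlog x_i$ vanishes in $\Omega^1_{\bK/\bK_0}$ for every $k$. So the $\bK_0$-span of $\dlog x_0,\dots,\dlog x_n,\dlog g$ in $\Omega^1_{\bK/\bK_0}$ has dimension at most $N-r$.

  The group $\bK^*/\bK_0^*$ embeds in the group of divisors on a normal projective model of $\bK$ over $\bK_0$. Taking residues along these divisors, we see that its subgroup generated by $x_0,\dots,x_n,g$ is free of rank $s\le N-r$. Let $y_1,\dots,y_s$ represent a basis. Then $x_i\in\bK_0^*\,y^{m_i}$ and $g\in\bK_0^*\,y^{m}$ for some $m_i,m\in\bZ^s$. Since $\bK$ is algebraic over $\bK_0(y_1,\dots,y_s)$, we get $s=N-r$, and the $y_k$ are algebraically independent over $\bK_0$.

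  For $0\ne\lambda\in\bZ^s$, let $\nu$ be a divisorial valuation of $\bK$ lying over the monomial valuation of $\bK_0(y_1,\dots,y_s)$ with weights $\lambda$, trivial on $\bK_0$. The form $\bigwedge\dlog x_i$ is a $\bK_0^*$-multiple of $\bigwedge d\psi_k\wedge\bigwedge\dlog y_k$, so its log order at $\nu$ is zero. By \eqref{eq:g}, $\alpha(\nu)=-\nu(g)$, and Lemma~\ref{lem:alpha}(2) gives $\langle\lambda,m_i-w_im\rangle\ge0$. This holds for all $\lambda$, so $m_i=w_im$ for all $i$. Thus $s\le1$, that is, $r\ge n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pencils}]
  Combine Lemmas~\ref{lem:heights} and \ref{lem:gauss}(2).
\end{proof}

We write $S_{\le j}=S_0\oplus\dots\oplus S_j$.

\begin{lemma}\label{lem:generation}
  Let $x$ be a frame of degree at most $w$.
  \begin{enumerate}
  \item The space $S_{\le Nw}$ spans $\bK$ over $\bC(x)$.
  \item If $\bK=\bC(x)$, then $J(x)$ lies in the subalgebra generated by $S_{\le Nw}$.
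  \end{enumerate}
\end{lemma}

\begin{proof}
  Take a sufficiently high log resolution $W\to V$, so that $\varphi=(1:x_0:\dots:x_n)$ is a morphism $W\to\bP^N$. By Lemma~\ref{lem:alpha}(2), the pullback of the hyperplane at infinity is at most $wH$. Put $\mathcal F=\varphi_*\cO_W(\lceil\frac12H-\Gamma\rceil)$. By Lemma~\ref{lem:regularity}, $\mathcal F(N)$ is globally generated. By \eqref{eq:sections}, its sections lie in $S_{\le Nw}$. So the $\bC[x]$-module $\mathcal F(\bA^N)\subset\bK$ is generated by elements of $S_{\le Nw}$. This gives (1).

  In (2) the morphism $\varphi$ is birational. Write $J(x)=G/f^l$ with $G,f\in\bC[x]$. Over $\bA^N$ one has $-\Gamma=K_{W/\bA^N}-\frac1l\dv J(x)$. Hence $\mathcal F(\bA^N)$ contains $f^{-1}\cJ(\frac1l\dv G)$, where $\cJ$ is the multiplier ideal on $\bA^N$. By the subadditivity theorem \cite[9.5.20]{Laz04}, $G\in\cJ(\dv G)\subset\cJ(\frac1l\dv G)^l$. So $J(x)\in\mathcal F(\bA^N)^l$.
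\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toric}]
  Let $x$ be the given frame. In the free abelian group $\bK^*/\bC^*$, let $\Lambda$ be the saturation of the subgroup generated by the $x_i$. It is a lattice of rank $N$, and its elements are homogeneous. We call them \emph{monomials}, and choose multiplicative representatives $\chi^m$, $m\in\Lambda$.

  \smallskip
  \emph{Step 1: every nonzero homogeneous $y\in S_{\le N^2w}$ is a constant multiple of a monomial.}
  The functions $\phi_i$ of Lemma~\ref{lem:gauss}(1) have height at most $(N+1)^2w=\tau^2w/4$. Suppose that one of them is not constant. Complete it to a transcendence basis of $\bC(X)$ by $n-1$ functions from Lemma~\ref{lem:gauss}(2). Then Lemma~\ref{lem:heights} gives $e\,(lw)^n\ge4l/\tau^{n+1}$, contrary to the assumption. So the $\phi_i$ are constants. Taking residues gives $\dv y=\sum\phi_i\dv x_i$ on $V$. The divisors $\dv x_i$ are linearly independent, so the $\phi_i$ are rational, and the class of $y$ lies in $\Lambda$.

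  \smallskip
  \emph{Step 2: a Laurent polynomial.}
  By Step 1 and Lemma~\ref{lem:generation}(1), $\bK$ is the function field of the torus $\Spec\bC[\Lambda]$. The Hermite normal form gives a basis $x_0',\dots,x_n'$ of $\Lambda$ whose members are products of rational powers of the $x_i$ with exponents in $[0,1]$. Since $S$ is normal, $x'$ is a frame, of degree at most $Nw$. By Lemma~\ref{lem:generation}(2) and Step 1, $J(x')$ is a linear combination of monomials \emph{each of which lies in $S$}.

  Let $g\in\bC[\Lambda]$ be defined by \eqref{eq:g} for the frame $x'$, and let $\Pi\subset\{\deg=1\}$ be its Newton polytope. Every prime divisor $\nu$ of $\Spec S$ restricts to a functional $\xi_\nu\in\Lambda^\vee$, and only finitely many of these are nonzero. Let $P$ be the subset of $\{\deg=1\}$ where all $\xi_\nu\ge0$. For $j\ge1$, the monomials in $S_j$ are the lattice points of $jP$. The set $P$ has dimension $n$, since it contains the exponents of the $x_i$ divided by $w_i$.

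  The toric valuation given by a primitive $\xi\in\Lambda^\vee$ has $\alpha=-\min_\Pi\xi$. So Lemma~\ref{lem:alpha}(2) says that $\min_P\xi\ge\min_\Pi\xi$ for all $\xi$. Thus $P\subset\Pi$.

  \smallskip
  \emph{Step 3: $-\min_\Pi\xi_\nu\le l$ for every prime divisor $\nu$ of $\Spec S$.}
  Let $k$ be the number of monomials in $g$. The $k$ monomials of $J(x')$ lie in $S_j$ for some $j\le lN^2w+1\le\tau^2lw/4$. They map $X$ to a nondegenerate $n$-dimensional subvariety of $\bP^{k-1}$, whose degree is at least $k-n$. So
  \[
    k\le e\,j^n+n\le l/4+n\le l .
  \]

  Let $a\ge0$ be the log order of $\bigwedge\dlog x_i'$ at $\nu$. The forms $\dlog x_i'$ are logarithmic along $\nu$. By Cramer's rule, an invariant vector field $\partial$ on the torus becomes logarithmic after multiplication by the $a$-th power of a uniformizer. Hence $\partial$ lowers $\nu$ by at most $a$. For general $\partial$, any one monomial of $g$ can be extracted from $g$ by applying $k-1$ operators of the form $\partial-\mathrm{const}$. Therefore $\min_\Pi\xi_\nu\ge\nu(g)-(k-1)a$. By \eqref{eq:g} and Lemma~\ref{lem:alpha}(1),
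  \[
    -\min\nolimits_\Pi\xi_\nu\le la-\nu(g)=\alpha(\nu)\le l .
  \]

  \smallskip
  \emph{Step 4: the inequality.}
  Theorem~\ref{thm:polytopes} now gives $z+\theta\Pi\subset P$ with $\theta\ge1/d$. Let $\pi\colon Y\to X$ be a resolution which dominates the toric variety of $\Pi$, and let $M$ be the pullback of the divisor defined by $\Pi$. It is big and base point free, and $M^n$ is the normalized volume $\Vol\Pi$. For sufficiently divisible $j$, the monomials in $j(z+\theta\Pi)$ span a subsystem of $|j\pi^*A|$ with moving part $j\theta M$. So $\pi^*A-\theta M$ is $\bQ$-effective, and so is $d\,\pi^*A-M$. This is part (2) of Theorem~\ref{thm:main}. Also,
  \[
    e\ge\Vol P\ge\theta^n\Vol\Pi\ge d^{-n}.
  \]

  \smallskip
  \emph{Step 5: the case of equality.}
  If $e=d^{-n}$ then $\theta=1/d$, the polytope $\Pi$ is a unimodular simplex, and $P=z+\theta\Pi$. Subtracting a nonzero effective divisor from a big and nef divisor strictly lowers its volume \cite[Theorem A]{FKL16}. So $\pi^*A\sim_\bQ\theta M$, and $S_j$ is spanned by monomials for sufficiently divisible $j$. By normality, $S$ is the toric ring of the cone over $P$. Thus $X=\bP^n$, the vertices $\chi^{m_1},\dots,\chi^{m_N}$ of $\Pi$ are its homogeneous coordinates, and $g$ is a linear form involving all of them.

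  By the last part of Theorem~\ref{thm:polytopes}, the $N$ toric divisors $\nu_i$ of $\Spec S$ can be numbered so that $\alpha(\nu_i)=l$ and $\nu_i(\chi^{m_i}/\chi^{m_j})=u_i+1$ for $j\ne i$. By \eqref{eq:alpha} with $c=u_i+1$, the $i$-th coordinate hyperplane has coefficient $1-1/(u_i+1)$ in $B$. Any other prime divisor of $X$ has $c=1$ and $\alpha=l-\nu(g)$. So its coefficient is $1/l$ if it is the hyperplane $g=0$, and $0$ otherwise. This is Example~\ref{ex:main}.
\end{proof}

\section{Subvarieties through a very general point}\label{sec:subvarieties}

Put $K^0(\Phi_l)=1$. We need two remarks about $\Phi_l$.

First, a projective log smooth pair of dimension $m$ with coefficients in $\Phi_l$ and big log canonical divisor has volume at least $K^m(\Phi_l)$. To see this, replace the coefficients $1$ by $1-1/r$ with $r\gg0$ and take the log canonical model \cite{BCHM10}.

Second, if a log canonical pair has coefficients in $\Phi_l$, then so does the different on the normalization of a component with coefficient $1$, cf.~\cite{PS09}. Indeed, its coefficients are at most $1$ and have the form $1-(1-\sigma)/r$, where $r\ge1$ is an integer and $\sigma$ is a sum of elements of $\Phi_l$. If $\sigma<1$ then at most one summand is outside $\frac1l\bZ$, because such summands are at least $\frac12$. So $1-\sigma=k/(lm)$ with $k\le l$.

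Let $(V',\Sigma)$ be a normal quasiprojective pair with $\Sigma\ge0$. We call a subvariety $Z$ an \emph{exceptional center} if, near the generic point of $Z$, the pair is log canonical and has exactly one non-klt place $E$, whose center is $Z$. On a log resolution $f\colon Y\to V'$ write $K_Y+E+\Xi=f^*(K_{V'}+\Sigma)$. For a prime divisor $F$ on a normal model of $Z$, let $\mu(F)$ be the discriminant coefficient. That is, $1-\mu(F)$ is the log canonical threshold of the pullback of $F$ with respect to $(E,\Xi|_E)$, over the generic point of $F$.

\begin{lemma}\label{lem:subadjunction}
  Let $Z$ be an exceptional center, with normalization $Z'$.
  \begin{enumerate}
  \item If $F$ is a prime divisor on $Z'$ then $\mu(F)\ge0$. If, in addition, $F$ maps into a component of $\lfloor\Sigma\rfloor$ other than $Z$, then $\mu(F)\ge1$.
  \item If $Z$ is projective and $U\to Z$ is a resolution, then the divisor $(K_{V'}+\Sigma)|_U-\big(K_U+\sum\mu(F)F\big)$ is pseudo-effective.
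  \end{enumerate}
\end{lemma}

\begin{proof}
  The divisor in (2) is the moduli part of subadjunction. It is the pushforward of a nef divisor on a higher model, see \cite{Kaw98}, \cite[\S8.6]{Kol07}.

  For (1), note that $f_*\cO_Y(-\lfloor\Xi\rfloor)\to f_*\cO_E(-\lfloor\Xi\rfloor)$ is surjective by relative Kawamata--Viehweg vanishing. The source is an ideal of $\cO_{V'}$ which vanishes on the components of $\lfloor\Sigma\rfloor$ other than $Z$. Let $\zeta\in Z$ be the generic point of the image of $F$. Choose a rational function $h$ on $Z$ which has order exactly $\lfloor\mu(F')\rfloor$ along each prime divisor $F'\subset Z'$ over $\zeta$.

  If a prime divisor of $E$ has multiplicity $r$ in the pullback of $F'$ and coefficient $c$ in $\Xi|_E$, then $c+r(1-\mu(F'))\le1$. This implies $\lfloor c\rfloor\le r\lfloor\mu(F')\rfloor$. The components of $\Xi|_E$ dominating $Z$ have $c<1$. So $h$ is a section of $f_*\cO_E(-\lfloor\Xi\rfloor)$ at $\zeta$, and thus it is the restriction of an element of that ideal. Both claims follow.
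\end{proof}

We return to the cone $(V,\Delta)$ of Section~\ref{sec:method}.

\begin{theorem}\label{thm:subvarieties}
  Let $Z\subset V$ be a subvariety of dimension $m$, $1\le m\le n$, through a very general point. Assume that $Z$ is an exceptional center of $(V,\Delta+\Theta)$ for some effective $\Theta\sim_\bQ cH$. Then
  \[
    (c+2/l)^m\,(H^m\cdot Z)\ \ge\ K^{m-1}(\Phi_l)/l .
  \]
\end{theorem}

\begin{proof}
  The Hilbert scheme of $V$ has countably many components, so $Z$ is a general member of a covering family. Cutting down the base and resolving, we obtain a smooth projective morphism $\cU\to T$ to a smooth variety, a relative simple normal crossing divisor $\mathcal D\subset\cU$, a dominant morphism $\varphi\colon\cU\to V$ and a fiber $U$ with the following properties. The morphism $\varphi$ is \'etale outside $\mathcal D$, and $\mathcal D$ contains $\varphi^{-1}(\Supp\Delta\cup\Sing V)$. The morphism $U\to Z$ is birational, and $\mathcal D$ contains the divisors of $U$ which are exceptional over the normalization $Z'$.

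  Restricting the divisors $\Gamma$ and $H-H_0$ from $\cU$ to $U$, write
  \[
    \Gamma_U=\sum\Big(1-\frac{\alpha_F}l\Big)F,\qquad (H-H_0)|_U=\sum\beta_FF,\qquad \Delta_U=\Gamma_U+\frac{(H-H_0)|_U}l .
  \]
  Then $K_U+\Gamma_U\sim_\bQ0$, the $\alpha_F$ are integers, and $\alpha_F\ge\beta_F$ by Lemma~\ref{lem:alpha}(2). Define a boundary $B_U$ as follows. The coefficient of $F$ is $1$ if $\beta_F\ne0$ or if $F$ is exceptional over $Z'$. Otherwise it is $\max(0,1-\alpha_F/l)$. The pair $(U,B_U)$ is log smooth, it has coefficients in $\Phi_l$, and $B_U\ge\Delta_U$. Put $D=K_U+B_U$. We will show that
  \begin{equation}\label{eq:two-sided}
    (c+2/l)^m\,(H^m\cdot Z)\ \ge\ \vol(D+H/l)\ \ge\ K^{m-1}(\Phi_l)/l .
  \end{equation}

  \smallskip
  \emph{The first inequality.}
  At the generic point of $U$ the morphism $\varphi$ is \'etale, with trivial residue field extension. So $U$ is an exceptional center of $(\cU,\varphi^*\Theta)$, and its non-klt place is birational to the one over $Z$. The crepant pullback of $\Delta+\Theta$ to $\cU$ differs from $\varphi^*\Theta$ by a divisor which restricts to $\Delta_U$. Hence the discriminant $\sum\mu(F)F$ of $(V,\Delta+\Theta)$ on $U$ is the sum of $\Delta_U$ and the discriminant of $(\cU,\varphi^*\Theta)$. The latter is effective by Lemma~\ref{lem:subadjunction}(1), so $\sum\mu(F)F\ge\Delta_U$.

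  Applying Lemma~\ref{lem:subadjunction}(1) also to $(V,\Delta+\Theta)$, we find that $B_U\le\sum\mu(F)F+R$ for some effective divisor $R$ which is exceptional over $Z'$. By Lemma~\ref{lem:subadjunction}(2), $(c+1/l)H+R-D$ is pseudo-effective. This gives the first inequality in \eqref{eq:two-sided}.

  \smallskip
  \emph{The second inequality, when $p|_Z$ is generically finite.}
  In this case $D\ge K_U+\Delta_U\sim_\bQ p^*A/l$ is big. We use the positive intersection product $\langle D^{m-1}\rangle$ of \cite{BFJ09}. It is continuous in $D$, nonnegative on pseudo-effective divisors, positive on big ones, and $\langle D^{m-1}\rangle\cdot D=\vol(D)$. For a prime divisor $E$ one has $\langle D^{m-1}\rangle\cdot E>0$ if and only if $E$ is not contained in the augmented base locus $\mathbf B_+(D)$.

  Since $H|_U$ is big, it has a component $E$ with $\langle D^{m-1}\rangle\cdot E>0$. Replace the coefficients $1$ of $B_U$, except that of $E$, by $1-1/r$. For $r\gg0$ we get a plt pair whose log canonical divisor $D_r$ is big, with $E\not\subset\mathbf B_+(D_r)$. Then a positive multiple of $D_r$ is $\bQ$-linearly equivalent to the log canonical divisor of a klt pair. So the plt pair has a log canonical model by \cite{BCHM10}, and $E$ is not contracted on it. Adjunction to the image of $E$ gives $\langle D_r^{m-1}\rangle\cdot E\ge K^{m-1}(\Phi_l)$. By continuity, the same holds for $D$.

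  Next, $D+H/l\sim_\bQ(B_U-\Gamma_U+H_0/l)+p^*A/l$. The divisor in parentheses is effective because $\alpha_F\ge\beta_F$. Its coefficient along $E$ is $\alpha_E/l$, which is at least $1/l$, since $\alpha_E$ is an integer and $\alpha_E\ge\beta_E>0$. As $H$ is nef, we obtain
  \[
    \vol(D+H/l)\ge\langle D^{m-1}\rangle\cdot(D+H/l)\ge\langle D^{m-1}\rangle\cdot E/l\ge K^{m-1}(\Phi_l)/l .
  \]

  \smallskip
  \emph{The second inequality, when $Z$ is a union of fibers of $p$.}
  Now $p(Z)$ has dimension $m-1$ and passes through a very general point of $X$. Choose a family as above for $p(Z)\subset X$, with its normal crossing divisor containing the preimages of $\Supp A$ and $\Supp B$. Take for $\cU$ a resolution of its pullback to $V$. Let $C\to p(Z)$ be the resulting resolution, and $C'$ the normalization of $p(Z)$. The form $\omega$ induces a rational top form $\omega_C$ on $C$, and
  \[
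    -l\Gamma_U=\dv\big(t^{-1}(\omega_C\wedge\dlog t)^l\big),\qquad A|_C=l(\dv\omega_C+\Delta_C),
  \]
  where $\Delta_C$ has normal crossing support and coefficients at most $1$.

  The complement of $H\cup H_0$ in $Z'$ is $\Spec_{C'}\bigoplus_{j\in\bZ}\cO(\lfloor jA|_{C'}\rfloor)t^j$. Let $E$ be a prime divisor of $C'$, with coefficient $b_E$ in $\Delta_C$ and denominator $c_E$ in $A|_{C'}$. The computation in \eqref{eq:alpha} shows that the divisor $F\subset Z'$ over $E$ has $\alpha_F=lc_E(1-b_E)$. Let $B_C$ have coefficient
  \[
    1-\frac{\min(\alpha_F,l)}{lc_E}\in\Phi_l
  \]
  along each such $E$, and coefficient $1$ along the divisors exceptional over $C'$. Then $B_C\ge\Delta_C$. So $K_C+B_C$ is big, and its volume is at least $K^{m-1}(\Phi_l)$.

  Let $\sigma$ be a section of $r(K_C+B_C)$, with $r$ sufficiently divisible. All log orders of $\sigma\wedge(\dlog t)^r$ are nonnegative. Along a divisor $F$ as above, the log order is at least $r\min(\alpha_F,l)/l$. Along the divisors with $\beta_F=0$ which dominate $C$, the form is regular. So it is a section of $rD$. Taking moving parts, and using that $H$ is nef and has degree $1$ on the general fiber of $p$, we get $\vol(D+H/l)\ge\frac ml\vol(K_C+B_C)$. This proves \eqref{eq:two-sided}.
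\end{proof}

\section{Lower bound for $K^n(\Phi_l)$}\label{sec:lower-bound}

Fix a very general point $v\in V$. For $s\ge0$, let $\Bs_s$ be the intersection of the supports of all effective divisors $D\sim_\bQ H$ with $\mult_vD>s$. It is the base locus of a single linear system of multiples of such divisors. The \emph{successive minima} $\epsilon_1\ge\dots\ge\epsilon_N>\epsilon_{N+1}=0$ of $H$ are defined by the condition that $\Bs_s$ has codimension $i$ at $v$ exactly when $\epsilon_{i+1}\le s<\epsilon_i$. We use two known results.
\begin{enumerate}
\item[(a)] The analogue of Minkowski's second theorem \cite{AI20}: $H^N\le N!\,\epsilon_1\cdots\epsilon_N$.
\item[(b)] The differentiation lemma \cite{EKL95}, \cite{Nak05}, \cite[\S3]{AI20}: if $Z\ni v$ is an irreducible component of $\Bs_s$ and $D\sim_\bQ H$ is effective, then $\mult_ZD\ge\mult_vD-s$.
\end{enumerate}
Put
\[
  \rho_m=1/\epsilon_{N+1-m},\qquad y_m=(u_m+1)\rho_m,\qquad \kappa=\tau^N .
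\]
Thus $\rho_1\ge\dots\ge\rho_N$. By \eqref{eq:sylvester},
\begin{equation}\label{eq:rho-y}
  \rho_1\cdots\rho_m=l\,y_1\cdots y_m/u_{m+1}.
\end{equation}

\begin{lemma}\label{lem:frame}
  For some $w$ with $lw\le\tau y_1$ there is a frame of degree at most $w$.
\end{lemma}

\begin{proof}
  Let $s>(N+1)\rho_1$ be rational. The point $v$ is isolated in $\Bs_{s'}$ for every $s'<\epsilon_N$. So for some $c<s$ there is an effective $\Theta\sim_\bQ cH$ with $\mult_v\Theta\ge N+1$ which is klt in a punctured neighborhood of $v$. By Nadel vanishing on a log resolution, the sections of $\lceil sH-\Gamma\rceil$ separate tangent directions at $v$. By \eqref{eq:sections}, their homogeneous components contain a frame whose degrees are less than $s+1/l$.

  For $s$ close to $(N+1)\rho_1$, the largest degree $w$ in this frame is at most $(N+1)\rho_1+1/l$. Since $w\ge1$ and $l\ge2$, we get $w\le2(N+1)\rho_1=\tau\rho_1$.
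\end{proof}

\begin{lemma}\label{lem:recursion}
  Under the assumption of Proposition~\ref{prop:frame}, for $1\le m\le n$ one has
  \[
    (u_{m+1}+1)\max(\rho_{m+1},1/l)\ \ge\ \min(y_1,\dots,y_m)/\kappa .
  \]
\end{lemma}

\begin{proof}
  This is clear if $\rho_m\le2\rho_{m+1}$. So assume that $\epsilon_j>2\epsilon_{j+1}$, where $j=N-m$. Let $Z\ni v$ be a component of $\Bs_{\epsilon_{j+1}}$ of codimension $j$, and let $\eta>0$ be small. Choose successively effective divisors $D_1,\dots,D_j\sim_\bQ H$ with $\mult_vD_i>\epsilon_i-\eta$ which intersect properly at $v$. By (b), $\mult_ZD_i>\epsilon_i/2$. So $Z$ is a component of their intersection. Since $H$ is nef, B\'ezout's inequality and (a) give
  \[
    H^m\cdot Z\le\frac{2^jH^N}{\epsilon_1\cdots\epsilon_j}\le\frac{2^nN!}{\rho_1\cdots\rho_m}.
  \]

  The subvariety $Z$ is also a component of $\Bs_{\epsilon_j-\eta}$, and the divisors defining this locus have multiplicity greater than $\epsilon_j/2$ along $Z$. Take the log canonical threshold of their linear system at the generic point of $Z$, and apply tie breaking \cite[\S8.7]{Kol07}. This makes $Z$ an exceptional center of $(V,\Delta+\Theta)$ for some effective $\Theta\sim_\bQ cH$ with $c\le2j/\epsilon_j\le2n\rho_{m+1}$. By Theorem~\ref{thm:subvarieties} and \eqref{eq:rho-y},
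  \[
    2^nN!\,\big(2N\max(\rho_{m+1},1/l)\big)^m\ \ge\ \frac{\rho_1\cdots\rho_m}{l\,u_{m+1}^{m-1}}=\frac{y_1\cdots y_m}{u_{m+1}^m}.
  \]
  It remains to take the $m$-th root and to note that $2N\cdot2^nN!\le\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
  Take the frame of Lemma~\ref{lem:frame}. Suppose first that $\rho_m<1/l$ for some $m\le N$, and take the smallest such $m$. Repeated use of Lemma~\ref{lem:recursion} gives
  \[
    y_1\le\kappa^{m-1}(u_m+1)/l\le\kappa^n d/u_N\le\kappa^nd/l .
  \]
  So $lw\le\tau^{nN+1}d/l\le\tau^{N^3}d/l$.

  Otherwise the same lemma gives $y_m\ge y_1/\kappa^{m-1}$ for all $m\le N$. By (a) and \eqref{eq:rho-y},
  \[
    e\le\frac{N!\,d}{y_1\cdots y_N}\le\frac{N!\,\kappa^{nN/2}d}{y_1^N}.
  \]
  So $e\,(lw)^N\le\tau^{2N+nN^2/2}d\le\tau^{N^3}d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We use induction on $n$. The bound on $l$ increases with $n$, so the theorem holds for the same $l$ in smaller dimensions. Thus Proposition~\ref{prop:frame} applies; for $n=1$ its assumption is empty. Let $w$ be the number it provides. If $e\,(lw)^n\le l/\tau^{2n}$, we are done by Proposition~\ref{prop:toric}.

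  If not, then both alternatives of Proposition~\ref{prop:frame} give $lw\le\tau^{N^3+2n}d/l$. Since $l\ge\tau^{(N+1)^3}$, the number $d'=n\tau lw$ is strictly less than $d$. By Proposition~\ref{prop:pencils}, $d'\pi^*A-M$ is $\bQ$-effective for some big base point free $M$. As $dA=u(K_X+B)$, this proves (2). It also gives $e\ge(d')^{-n}>d^{-n}$, so (1) holds with strict inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  Put $L=K_X+B$ and write $u\,\pi^*L\sim_\bQ M+G$ with $G\ge0$, on a log resolution $Y$. For an irreducible curve $C$ through a general point $y\in Y$ one has $u\,\pi^*L\cdot C\ge M\cdot C\ge\mult_yC$. This proves the first claim.

  Let $m>(n+1)u$ be a multiple of $l$. Since $l$ divides $u$, we have $m-1>(n+1)u$. So $Q=(m-1)\pi^*L-(n+1)(M+G)$ is big and nef. Apply Lemma~\ref{lem:regularity} to the morphism $Y\to\bP^n$ given by $n+1$ general sections of $M$. It shows that $K_Y+\lceil Q\rceil+nM$ separates the points of a general fiber. Hence $K_Y+\lceil Q\rceil+(n+1)M$ defines a birational map.

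  The pushforward of this divisor to $X$ is at most $mK_X+\lceil(m-1)B\rceil$. For a coefficient $b=1-k/(lr)$ one has $mb\in\frac1r\bZ$ and $b\ge1-1/r$, so $\lfloor mb\rfloor\ge(m-1)b$. Thus the pushforward is at most $\lfloor mL\rfloor$.
\end{proof}

\begin{remark}
  Sections~\ref{sec:polytopes} and \ref{sec:subvarieties} and Propositions~\ref{prop:pencils} and \ref{prop:frame} hold for every $l\ge2$. A large $l$ is needed to dispose of the pairs not covered by Proposition~\ref{prop:toric}. For $l=2$ the factor $l$ gained on those pairs cannot absorb the constants, so Koll\'ar's conjecture for standard coefficients requires a further idea.
\end{remark}

\begin{thebibliography}{BCHM10}

\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994), 779--810.

\bibitem[AL19]{AL19} V.~Alexeev and W.~Liu, \emph{Open surfaces of small volume}, Algebr. Geom. \textbf{6} (2019), 312--327; arXiv:1612.09116.

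\bibitem[AM04]{AM04} V.~Alexeev and S.~Mori, \emph{Bounding singular surfaces of general type}, Algebra, arithmetic and geometry with applications, Springer, 2004, 143--174.

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020); arXiv:1901.09341.

\bibitem[Ave12]{Ave12} G.~Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. \textbf{26} (2012), 515--526.

\bibitem[AKN15]{AKN15} G.~Averkov, J.~Kr\"umpelmann, and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015), 118--166.

\bibitem[BDY26]{BDY26} P.~Bie, P.~Du, and Z.~Yu, \emph{The minimum canonical volume of threefolds of general type}, arXiv:2611.12786.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

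\bibitem[BFJ09]{BFJ09} S.~Boucksom, C.~Favre, and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[FKL16]{FKL16} M.~Fulger, J.~Koll\'ar, and B.~Lehmann, \emph{Volume and Hilbert function of $\bR$-divisors}, Michigan Math. J. \textbf{65} (2016), 371--387.

\bibitem[HMX13]{HMX13} C.~Hacon, J.~McKernan, and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013), 1077--1111.

\bibitem[HMX14]{HMX14} C.~Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[Kap91]{Kap91} M.~Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. \textbf{290} (1991), 277--285.

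\bibitem[Kaw98]{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem[Kol94]{Kol94} J.~Koll\'ar, \emph{Log surfaces of general type; some remarks}, Contemp. Math. \textbf{162} (1994), 261--275.

\bibitem[Kol07]{Kol07} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LL23]{LL23} J.~Liu and W.~Liu, \emph{The minimal volume of surfaces of log general type with non-empty non-klt locus}, arXiv:2308.14268.

\bibitem[LL26]{LL26} J.~Liu and W.~Liu, \emph{The minimal volume of stable surfaces of rank one}, arXiv:2605.05641.

\bibitem[LS23]{LS23} J.~Liu and V.~V.~Shokurov, \emph{Optimal bounds on surfaces}, arXiv:2305.19248.

\bibitem[Nak05]{Nak05} M.~Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005), 3285--3297.

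\bibitem[PS09]{PS09} Yu.~Prokhorov and V.~V.~Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009), 151--199.

\bibitem[Sou05]{Sou05} K.~Soundararajan, \emph{Approximating 1 from below using $n$ Egyptian fractions}, arXiv:math/0502247.

\bibitem[Tot24]{Tot24} B.~Totaro, \emph{Klt varieties with conjecturally minimal volume}, Int. Math. Res. Not. (2024); arXiv:2210.11354.

\bibitem[Zou24]{Zou24} Y.~Zou, \emph{Optimal upper bounds for anti-canonical volumes of singular toric Fano varieties}, arXiv:2407.19870.

\end{thebibliography}

\end{document}
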